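\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[$U_q(\gl_N)$ and a generalization of the Koornwinder polynomials]{The quantum algebra $U_q(\gl_N)$ and a six-parameter generalization of the Koornwinder polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Symmetric polynomials orthogonal with respect to the weight of a Gustafson beta integral of type II on $SU(N)$ are constructed for every $N$. They depend on six parameters besides $q$ and contain the Koornwinder polynomials as a special case. They are shown to be self-dual and to diagonalize $N-1$ commuting $q$-difference operators, and their norms and a recurrence relation are obtained explicitly. The construction rests on the solution of a Racah problem: the $6j$-symbols of $U_q(\gl_{2n})$ for two rectangular and two near-rectangular representations with $n$ rows are values of these polynomials. When three of the representations are rectangular, they reduce to the multivariable $q$-Racah polynomials of van Diejen and Stokman.
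\end{abstract}
\maketitle

\section{Introduction}
This paper introduces a family of multivariable Askey--Wilson polynomials lying above the Koornwinder polynomials, and identifies it with Racah coefficients of the quantum algebra $U_q(\gl_N)$.

The Koornwinder polynomials $K_\mu(x_1,\dots,x_n)$ depend on $q$ and on five parameters $t,t_0,\dots,t_3$ \cite{Ko}. They form a basis of the Laurent polynomials invariant under permutations and inversions of the variables, and they diagonalize the operator
\begin{equation}\label{Koornwinder}
\begin{gathered}
\sum_{i=1}^n\big[a_i(x)(T_i-1)+a_i(x^{-1})(T_i^{-1}-1)\big],\\
a_i(x)=\frac{\prod_{s=0}^3(1-t_sx_i)}{(1-x_i^2)(1-qx_i^2)}\prod_{l\ne i}\frac{(1-tx_ix_l)(1-tx_i/x_l)}{(1-x_ix_l)(1-x_i/x_l)},
\end{gathered}
\end{equation}
where $T_i$ multiplies the $i$th variable by $q$. The eigenvalues are
\begin{equation}\label{K-eigen}
\sum_{i=1}^n\big[t^{i-1}(q^{-\mu_i}-1)+q^{-1}t_0t_1t_2t_3\,t^{2n-1-i}(q^{\mu_i}-1)\big].
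\end{equation}
Their weight is the integrand of Gustafson's beta integral on $Sp(n)$ \cite{Gu1}. Their duality and norms were established by van Diejen and Sahi \cite{vD,Sa}, and their truncations are the multivariable $q$-Racah polynomials of \cite{vDS}.

Gustafson also evaluated a beta integral of type II on $SU(N)$ \cite{Gu2}; see \cite{Sp} for its elliptic extension. With one parameter set to zero, and up to inversion of the variables, its integrand is
\begin{equation}\label{weight}
\Delta(z)=\prod_{i<j}\frac{(z_i/z_j,\;z_j/z_i;q)_\infty}{(az_iz_j,\;b/z_iz_j;q)_\infty}\;\prod_{i=1}^N\frac1{(cz_i,\;d_0/z_i,\;d_1/z_i,\;d_2/z_i;q)_\infty},
\end{equation}
where the product $z_1\cdots z_N=Z$ is fixed. We write $t=ab$ throughout. Only six of the seven parameters are essential, since all that follows is covariant under the rescaling
\begin{equation}\label{scaling}
(z;\,a,b,c,d_s,Z)\longmapsto(\theta z;\,a/\theta^2,\,b\theta^2,\,c/\theta,\,\theta d_s,\,\theta^NZ).
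\end{equation}
To our knowledge, no counterpart of Koornwinder's theory has been developed for \eqref{weight}.

In one variable, the $q$-Racah polynomials are the Racah coefficients of $U_q(\mathfrak{sl}_2)$ \cite{KR}. Genest, Vinet and Zhedanov showed that those with base $-q$ play the same role for $\mathfrak{osp}_q(1|2)$, by computing one intermediate Casimir operator in the eigenbasis of the other \cite{GVZ}. Increasing the number of tensor factors leads to the nested products of Gasper and Rahman \cite{GR,GIV,DD}. Less is known when the rank of the algebra is increased. Symmetric representations of $U_q(\gl_N)$ still give one-variable polynomials \cite{MMS,AMS}. Morozov asked which functions replace them for more general representations, and proposed multiple sums in the rectangular case \cite{Mo}. The Koornwinder polynomials are known to be spherical functions on quantum Grassmannians \cite{NDS,OS}.

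Here we solve the Racah problem for two rectangular and two near-rectangular representations of $U_q(\gl_{2n})$. The intermediate Casimir operator is found to act as
\begin{equation}\label{D}
\begin{gathered}
D=\sum_{i\ne j}A_{ij}(z)\,(T_iT_j^{-1}-1),\\
A_{ij}(z)=\frac{(1-cz_i)\prod_{s=0}^2(1-d_s/z_j)}{(1-z_i/z_j)(1-qz_i/z_j)}\prod_{l\ne i,j}\frac{(1-az_iz_l)(1-b/z_jz_l)}{(1-z_i/z_l)(1-z_l/z_j)}.
\end{gathered}
\end{equation}
From this we deduce the main result, Theorem \ref{main}. For every $N$, even or odd, the operator $D$ has a basis of symmetric polynomial eigenfunctions. These are orthogonal for \eqref{weight}, they are self-dual, they have explicit norms and an explicit recurrence relation, and they diagonalize $N-1$ commuting difference operators. For $N=2n$ they give the Racah coefficients (Theorem \ref{truncation}), and for $Z=b^n$ they restrict to the Koornwinder polynomials with all five parameters free (Theorem \ref{reduction}).

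Several ideas are borrowed. The overall strategy is that of \cite{GVZ}. The choice of representations is suggested by the description of the double affine Hecke algebra of type $C^\vee C_n$, in its classical and rational limits, through four conjugacy classes in $GL_{2n}$ \cite{EGO,ELOR,CR}. In those works three classes have eigenvalue multiplicities $(n,n)$ and one has $(n,n-1,1)$, whereas we take two of each kind. The matrices of Subsection 2.3 belong to Simpson's rigid ``even family'' \cite{Si}, whose additive version was made explicit by Gleizer \cite{Gl}. The passage from representations to generic parameters is modelled on Etingof and Kirillov \cite{EK}, and our degree function on partitions is the one that governs Knop's semisymmetric polynomials \cite{Kn}.

Section 2 collects the required representation theory. The Racah problem is solved in Section 3. In Section 4 the polynomials are constructed for arbitrary parameters and arbitrary $N$. Section 5 deals with special values of the parameters, and Section 6 lists some open questions.

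\section{The quantum algebra $U_q(\gl_N)$}
This section fixes the conventions, decomposes the product of a rectangle and a near-rectangle, and determines how the braiding with the vector representation acts on this product. In Sections 2 and 3, $N=2n\ge4$ and $q\in(0,1)$ is transcendental.

\subsection{Modules and Casimir operators}
We normalize $U_q(\gl_N)$ so that the quantum numbers are $(q^{x/2}-q^{-x/2})/(q^{1/2}-q^{-1/2})$. The facts in this subsection are standard \cite{NT,Tu}. The finite-dimensional unitary modules of type 1 form a semisimple ribbon category. The quantum trace $\Tr$ is positive, the braiding satisfies $c_{A,B}^*=c_{B,A}$, and Frobenius reciprocity is isometric for the inner product $\langle f,g\rangle=\Tr(g^*f)$. The irreducible modules $V_\lambda$ are labelled by the dominant weights $\lambda\in\mathbb Z^N$ and multiply by the Littlewood--Richardson rule. Put
\[
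z_i(\lambda)=q^{\lambda_i-i+1},\qquad \delta_i(z)=\prod_{l\ne i}\frac{z_l-qz_i}{z_l-z_i}.
\]
Let $V$ be the vector representation, with weights $\ve_1,\dots,\ve_N$, and let $X_A=c_{V,A}c_{A,V}$, a positive operator on $A\otimes V$. On the summand $V_{\lambda+\ve_i}$ of $V_\lambda\otimes V$ one has
\begin{equation}\label{contents}
X_{V_\lambda}=z_i(\lambda),\qquad \frac{\dim_qV_{\lambda+\ve_i}}{\dim_qV_\lambda}=q^{(1-N)/2}\,\delta_i(z(\lambda)).
\end{equation}
The hexagon identities give
\begin{equation}\label{hexagon}
(1\otimes X_B)^{-1}X_{A\otimes B}=(1\otimes c_{B,V})^{-1}(X_A\otimes1)(1\otimes c_{B,V}).
\end{equation}
The Casimir operator $C_j$ of a module $A$ is the partial trace over $\Lambda^jV$ of the inverse double braiding on $A\otimes\Lambda^jV$. It acts on $V_\lambda$ as $q^{j(1-N)/2}e_j(1/z(\lambda))$, where $e_j$ is the elementary symmetric polynomial.

\subsection{Rectangles and near-rectangles}
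For integers $p,k\ge0$ and $m\ge r$, let $W$ and $R$ be the modules with highest weights
\[
W:\ (p+k,\,p^{\,n-1},\,0^n),\qquad R:\ (m^n,\,r^n),
\]
where exponents indicate repetition. Put $L=p+m+r$. The product $W\otimes R$ is multiplicity-free \cite{St}; we need the list of its constituents.

\begin{lemma}\label{LR}
The module $W\otimes R$ is the sum, without multiplicity, of the $V_\lambda$ such that $\sum\lambda_i=nL+k$ and
\begin{align}
\lambda_i+\lambda_{N+1-i}&\ge L\quad(1\le i\le n),&\lambda_n&\ge m,\quad\lambda_N\ge r,\label{lower}\\
\lambda_i+\lambda_{N+2-i}&\le L\quad(2\le i\le n),&\lambda_{n+1}&\le m.\label{upper}
\end{align}
\end{lemma}
\begin{proof}
Twisting by a power of the determinant, we may take $r=0$. If $V_\lambda$ occurs, then $\lambda$ contains $(m^n)$ and the columns of $\lambda/(m^n)$ have height at most $n$, so that $\lambda_{n+1}\le m$. The skew diagram is then the disconnected union of $\alpha=(\lambda_1-m,\dots,\lambda_n-m)$ and $\beta=(\lambda_{n+1},\dots,\lambda_N)$. The multiplicity is therefore that of $V_\alpha$ in the $GL_n$-module $\det^p\otimes\operatorname{Sym}^k\otimes V_\beta^*$. By Pieri's rule it is $1$ if the sizes match and $\alpha_i\ge p-\beta_{n+1-i}\ge\alpha_{i+1}$, and it is $0$ otherwise.
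\end{proof}

These inequalities force $\lambda$ to be dominant. For $i\ne j$ they imply
\begin{equation}\label{pairs}
\lambda_i+\lambda_j\ge L\ \text{ if }i+j\le N+1,\qquad\lambda_i+\lambda_j\le L\ \text{ if }i+j\ge N+2.
\end{equation}

\subsection{Matrix elements of the braiding}
Let $V_\mu$ occur in $W\otimes R\otimes V$, and let $S$ be the set of $i$ such that $V_{\mu-\ve_i}$ occurs in $W\otimes R$. The two spaces
\[
\Hom(V_\mu,W\otimes R\otimes V),\qquad \Hom(V_\mu,R\otimes W\otimes V)
\]
have orthonormal bases indexed by $S$, formed by the maps that factor through $V_{\mu-\ve_i}\otimes V$. In these bases $X_{W\otimes R}$ and $X_{R\otimes W}$ act as $Y=\operatorname{diag}(y_i)_{i\in S}$, where $y_i=q^{\mu_i-i}$. Define a Hermitian matrix $X$ by
\begin{equation}\label{X}
X=q^{-n}X_R\ \text{ on the first space},\quad X=q^{-n}Y^{1/2}X_W^{-1}Y^{1/2}\ \text{ on the second}.
\end{equation}
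Put $g_1=q^{m-n}$, $g_2=q^{r-N}$, $\sigma=q^{L-N-1}$ and $G(x)=(x-g_1)(x-g_2)$, and introduce the following rational functions of $y_1,\dots,y_N$:
\begin{gather*}
\pi_i=\frac{\sigma^{1-n}}{y_i}\prod_{l\ne i}\frac{\sigma-y_iy_l}{y_l-y_i},\qquad\quad
\xi_i=y_i+y_i\,G(y_i)\,\frac{1+\pi_i}{\sigma-y_i^2},\\
\chi_{ij}=\sigma^{2-N}G(y_i)G(y_j)\,\frac{\prod_{l\ne i,j}(\sigma-y_iy_l)(\sigma-y_jy_l)}{\prod_{l\ne i}(y_l-y_i)\prod_{l\ne j}(y_l-y_j)}.
\end{gather*}
Since $\pi_i=-1$ when $y_i^2=\sigma$, the function $\xi_i$ has no pole there.

\begin{lemma}\label{three}
On both spaces, $X_{ii}=\xi_i$ and $|X_{ij}|^2=\chi_{ij}$ for $i\ne j$ in $S$.
\end{lemma}
\begin{proof}
By \eqref{contents} and \eqref{hexagon}, one has $G(X)=0$, and $\Theta=X^{-1}Y$ is diagonalizable with eigenvalues among the three distinct numbers
\begin{equation}\label{gamma}
1,\qquad\frac{\sigma}{g_1g_2}=q^{p+n-1},\qquad\gamma=q^{p+k+n}=\frac{y_1\cdots y_N}{\sigma^{n-1}g_1g_2}.
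\end{equation}
The multiplicity of $\gamma$ is that of $V_\mu$ in $W^+\otimes R$, where $W^+$ is $W$ with $k$ replaced by $k+1$. As $\mu$ satisfies \eqref{lower}, this multiplicity is $1$ if $\mu$ satisfies \eqref{upper}, and $0$ otherwise. Hence
\[
g_1g_2\Theta+\sigma\Theta^{-1}=g_1g_2+\sigma+uv^{T},
\]
where $uv^T$ is a non-zero multiple of the spectral projector of $\Theta$ for $\gamma$. Substituting $g_1g_2X^{-1}=g_1+g_2-X$ gives
\begin{equation}\label{Sylvester}
(\sigma-y_iy_j)(X_{ij}-y_i\delta_{ij})=y_i\big(G(y_i)\delta_{ij}+u_iv_j\big),\qquad i,j\in S.
\end{equation}

\emph{Case 1: $\mu$ violates \eqref{upper}.} Suppose first that $\mu_{n+1}=m+1$. Then $S=\{n+1\}$ and $\xi_{n+1}=y_{n+1}=g_1$. The column argument in the proof of Lemma \ref{LR} shows that $V_\mu$ does not occur in $W\otimes V_{(m^n,r+1,r^{n-1})}$, so that $X=g_1$.

Otherwise $\mu_i+\mu_j=L+1$ for some $i\ne j$ with $i+j=N+2$. Then $S\subset\{i,j\}$, $y_iy_j=\sigma$ and $\pi_i=\pi_j=0$. Since $uv^T=0$, equation \eqref{Sylvester} gives the diagonal entries. If $S=\{i,j\}$, then $|X_{ij}|^2=-G(X_{ii})=-G(y_i)G(y_j)/(y_i-y_j)^2=\chi_{ij}$.

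\emph{Case 2: $\mu$ satisfies \eqref{upper}.} By \eqref{pairs}, for $i\ne j$ one has $y_iy_j=\sigma$ exactly when $i+j=N+1$ and $\mu_i+\mu_j=L$. Likewise $y_i=g_1$ exactly when $i=n$ and $\mu_n=m$, and $y_i=g_2$ exactly when $i=N$ and $\mu_N=r$. Comparing with \eqref{lower}, we see that
\begin{equation}\label{S}
i\notin S\iff G(y_i)\pi_i=0.
\end{equation}
Since $\Theta^*=Y\Theta Y^{-1}$, the vector $v$ is proportional to $Y\bar u$. Thus $u$ and $v$ have the same support $S'\neq\emptyset$. By \eqref{Sylvester}, an off-diagonal entry $X_{ij}$ is non-zero exactly when $i,j\in S'$.

We claim that $S'=S$. Let a tilde denote division by $\sqrt\sigma$; we compute $\prod_{i\in S'}\tilde y_i$ in two ways. If $|S'|\ge2$, the restrictions of $X$ and $\Theta$ to $\mathbb C^{S'}$ have no common eigenvector, because it would be an eigenvector of $Y$ and hence a coordinate vector. The multiplicities $m_1,m_2$ of $g_1,g_2$ for $X$, and $m_1',m_2'$ of $1,\sigma/g_1g_2$ for $\Theta$, therefore satisfy $m_i+m_j'\le|S'|$. Since $m_1+m_2=m_1'+m_2'+1=|S'|$, it follows that $|m_1-m_2|+|m_1'-m_2'|\le1$. This also holds when $|S'|=1$. Taking determinants in $Y=X\Theta$, we get
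\begin{equation}\label{det}
\prod_{i\in S'}\tilde y_i=\gamma\,\tilde g_1^{\,s_1}\tilde g_2^{\,s_2},\qquad s_1+s_2\equiv|S'|\pmod2,
\end{equation}
with $s_1,s_2\in\{0,1\}$.

On the other hand, an index $i\in S\setminus S'$ gives a common eigenvector of $X$ and $\Theta$ on which $\Theta\ne\gamma$. Hence $\tilde y_i=1/\tilde g_h$ for $h=1$ or $2$, and $\tilde g_h\ne1$ by \eqref{S}. The complement of $S'$ in $\{1,\dots,N\}$ thus consists of pairs with $\tilde y_i\tilde y_j=1$ and, for each $h$, of at most one unpaired index with $\tilde y_i=\tilde g_h^{\pm1}$. The product of all the $\tilde y_i$ is $\gamma\tilde g_1\tilde g_2$. If $S'\ne S$, we obtain \eqref{det} a second time, now with exponents in $\{0,1,2\}$, and with $s_h=2$ for some $h$ such that $\tilde g_h\ne1$. The two pairs of exponents, with the $h$th listed first, differ by $(1,\pm1)$, $(2,2)$ or $(2,0)$. This gives $g_1g_2=\sigma$, $g_1=g_2$ or $\tilde g_h=1$, all of which are false. The claim is proved.

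Put $w_i=u_iv_i$. We may now divide the $i$th component of $Xu=Yu/\gamma$ by $u_i$. Together with \eqref{Sylvester}, this gives for $i\in S$
\begin{equation}\label{system}
X_{ii}=\frac{y_i}\gamma-\sum_{j\in S\setminus\{i\}}\frac{y_iw_j}{\sigma-y_iy_j},\qquad(\sigma-y_i^2)(X_{ii}-y_i)=y_i\big(G(y_i)+w_i\big).
\end{equation}
This linear system has at most one solution. Indeed, once the $X_{ii}$ are eliminated, a row with $y_i^2=\sigma$ prescribes $w_i$, and the remaining rows and columns form a Cauchy matrix with rescaled rows. Now let $y_1,\dots,y_N$ be independent variables, with $\gamma$ given by the last expression in \eqref{gamma}. Comparison of the residues and of the values at $x=\infty$ shows that
\[
1-\frac1\gamma+\frac{G(x)}{\sigma-x^2}+\sum_{j=1}^N\frac{G(y_j)\pi_j}{\sigma-xy_j}=\frac{(x-\sigma/g_1)(x-\sigma/g_2)}{\gamma\,(\sigma-x^2)}\prod_{l=1}^N\frac{x-y_l}{x-\sigma/y_l}.
\]
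Set $x=y_i$, then specialize the $y_l$ and use \eqref{S}. One finds that $X_{ii}=\xi_i$, $w_i=G(y_i)\pi_i$ solves \eqref{system}. Finally $|X_{ij}|^2=y_iy_jw_iw_j/(\sigma-y_iy_j)^2=\chi_{ij}$.
\end{proof}

\section{The Racah problem}
The two coupled bases are introduced in this section. The intermediate Casimir operator is identified with $D$, and the Racah coefficients are obtained from its eigenfunctions.

\subsection{Statement of the problem}
Let $W',R'$ be a second pair of modules as in Subsection 2.2, whose data carry primes. Suppose that
\[
\cH=\Hom(W\otimes R,\;R'\otimes W')\cong\Hom(R'^*\otimes W\otimes R,\;W')
\]
is not zero, and let $\Lambda$ be the set of common highest weights of $W\otimes R$ and $R'\otimes W'$. If $\iota_\lambda,\iota'_\lambda$ are isometric embeddings of $V_\lambda$ in these two products, the maps $f_\lambda=(\dim_qV_\lambda)^{-1/2}\iota_\lambda'\iota_\lambda^*$ form an orthonormal basis of $\cH$.

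Frobenius reciprocity, followed by taking adjoints, is an antiunitary map
\[
\cH\longrightarrow\Hom(W'\otimes R^*,\;R'^*\otimes W).
\]
The space on the right is of the same kind as $\cH$. We call it the \emph{dual problem}; dualizing twice gives back $\cH$. Its basis pulls back to a second orthonormal basis of $\cH$, denoted by $\hat f$. The \emph{Racah coefficients} are the inner products of the vectors of these two bases. They relate the coupling schemes $R'^*\otimes(W\otimes R)$ and $(R'^*\otimes W)\otimes R$.

The intermediate Casimir operators $Q_j$ and $\hat Q_j$ are the operators on $\cH$ induced by the action of $C_j$ on $W\otimes R$ and on $W'\otimes R^*$. They are diagonal in the first and in the second basis, respectively. In graphical terms, $\hat Q_j$ is a loop coloured by $\Lambda^jV$ around the legs $W'$ and $R^*$. Bending the leg $R^*$ back turns it into a partial trace:
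\[
\hat Q_1f=\Tr_V\big[(1\otimes X_{W'}^{-1})(f\otimes1)(1\otimes X_R)\big].
\]
Hence, in the bases of Subsection 2.3,
\begin{equation}\label{loop}
\langle\hat Q_1f_\lambda,f_{\lambda'}\rangle=\sum_{\mu=\lambda+\ve_i=\lambda'+\ve_j}\frac{\dim_qV_\mu}{(\dim_qV_\lambda\,\dim_qV_{\lambda'})^{1/2}}\,(X_{W'}^{-1})_{ji}\,(X_R)_{ij},
\end{equation}
where $\mu$ is dominant. Let $\Gamma$ be the set of vectors in $\{0,\pm1\}^N$ with sum zero. The same argument with $\Lambda^jV$ in place of $V$ shows that $\langle\hat Q_jf_\lambda,f_{\lambda'}\rangle$ vanishes unless $V_\lambda\otimes\Lambda^jV$ and $V_{\lambda'}\otimes\Lambda^jV$ have a common constituent. This requires that
\begin{equation}\label{support}
\lambda'-\lambda\in\Gamma,\ \text{ with at most }\min(j,N-j)\text{ entries equal to }1.
\end{equation}

\subsection{Spectra of the Casimir operators}
Write $L_+=\max(L,L')$ and $L_-=\min(L,L')$, and similarly for $m,r,k$. Define
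\begin{equation}\label{parameters}
\begin{gathered}
a=q^{N-L_-},\qquad b=q^{L_+-N+1},\qquad c=q^{n-m_-},\qquad Z=b^nq^{k_-},\\
d_0=q^{r_+-N+1},\qquad d_1=q^{r_--N+1},\qquad d_2=q^{m_+-n+1}.
\end{gathered}
\end{equation}
Parameter values obtained in this way will be called \emph{Racah points}. The set $\Lambda$ is cut out by \eqref{lower} with $L_+,m_+,r_+$ and by \eqref{upper} with $L_-,m_-$. Denote the slacks in the $N-1$ inequalities
\[
\lambda_N\ge r_+,\quad\lambda_2+\lambda_N\le L_-,\quad\lambda_2+\lambda_{N-1}\ge L_+,\quad\dots,\quad\lambda_n+\lambda_{n+1}\ge L_+
\]
by $\kappa_{N-1},\ \kappa_{N-2}-\kappa_{N-1},\ \dots,\ \kappa_1-\kappa_2$. Then $\kappa$ is a partition; from now on, partitions have at most $N-1$ parts. Up to a fixed permutation, $z(\lambda)$ is the point $z[\kappa]$ whose first $N-1$ coordinates are
\begin{equation}\label{grid}
z_{2i-1}[\kappa]=\zeta\,t^{1-i}q^{\kappa_{2i-1}},\qquad z_{2i}[\kappa]=b\,\zeta^{-1}t^{i-1}q^{-\kappa_{2i}},
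\end{equation}
where $\zeta=d_0t^{n-1}$, and whose last coordinate is fixed by $z_1\cdots z_N=Z$. We put
\[
\deg\kappa=\kappa_1+\kappa_3+\kappa_5+\cdots,
\]
which equals $\lambda_{n+1}+\dots+\lambda_N$ up to a constant. The three remaining inequalities identify $\Lambda$ with
\[
\cP=\{\kappa:\ \kappa_1\le M,\ \ \kappa_2\le M',\ \ (\kappa_1-\kappa_2)+\dots+(\kappa_{N-3}-\kappa_{N-2})\le K\},
\]
where the non-negative integers $K,M,M'$ are given by the truncation conditions
\begin{equation}\label{trunc}
Z=b^nq^K,\qquad c\,\zeta=q^{-M},\qquad d_2\,\zeta=b\,q^{-M'}.
\end{equation}

For given $K,M,M'\ge0$, let $\cT$ be the variety defined by \eqref{trunc}; it has coordinates $t,b,d_0,d_1$. For any integers $s\ge0$, $r\ge r'$ and any large $L$, the choice
\begin{gather*}
L'=L-s,\qquad k=K,\qquad k'=K+ns,\\
m=L-r-M'-(n-1)s,\qquad m'=r+M+(n-1)s
\end{gather*}
gives a Racah point on $\cT$. These points are Zariski dense in $\cT$. It follows that \emph{the Racah points at which $K,M,M'$ exceed any given bound are Zariski dense in the whole parameter space.}

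In the dual problem the rectangles are $((-r)^n,(-m)^n)$ and $((-r')^n,(-m')^n)$. After twisting both by $\det^{3n-1}$, which does not affect the bases, \eqref{parameters} yields the dual parameters
\begin{equation}\label{dual}
\begin{gathered}
(\hat a,\hat b,\hat c,\hat d_0,\hat d_1,\hat d_2)=(a\eta,\ b/\eta,\ d_0,\ c,\ q/d_2,\ q/d_1),\\
\hat Z=Z\,(\hat b/b)^n,\qquad\eta=d_0d_1d_2/qc.
\end{gathered}
\end{equation}
This involution preserves $t,K,M,M'$. A hat will always indicate that the dual parameters are used. Both bases are thus indexed by $\cP$, and we write them as $f_\kappa$ and $\hat f_\nu$. The operator
\[
B=\hat\zeta\,q^{(N+1)/2-3n}\,\hat Q_1
\]
has on $\hat f_\nu$ the eigenvalue $E_0+E(\nu)$, where
\begin{equation}\label{E}
E_0=\hat\zeta\,e_1(1/\hat z[0]),\qquad E(\nu)=\hat\zeta\,e_1(1/\hat z[\nu])-E_0.
\end{equation}
Since $q$ is transcendental, these eigenvalues are distinct for $\nu\in\cP$. Explicitly,
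\begin{multline}\label{E-explicit}
E_0+E(\nu)=\sum_{i=1}^nt^{i-1}q^{-\nu_{2i-1}}\\
+\frac{cd_0d_1d_2}{qb}\Big(\sum_{i=1}^{n-1}t^{N-1-i}q^{\nu_{2i}}+\frac{t^{n-1}b^n}Z\,q^{\nu_1-\nu_2+\dots+\nu_{N-1}}\Big).
\end{multline}

\subsection{Main observation: the Casimir operator and the operator $D$}
Put $C=c\,(t/q)^{n-1}$. By \eqref{contents}, \eqref{X}, \eqref{loop} and Lemma \ref{three}, the matrix of $B$ in the first basis satisfies
\begin{equation}\label{B}
B_{\lambda\lambda}=C\sum_{\lambda+\ve_i\text{ dominant}}\frac{\delta_i(z)\,\xi_i\,\xi_i'}{z_i},\qquad
|B_{\lambda'\lambda}|^2=C^2\,\delta_i(z)\delta_j(z')\,\frac{\chi_{ij}\chi_{ij}'}{y_iy_j},
\end{equation}
where $\lambda'=\lambda+\ve_i-\ve_j$, and all other entries vanish. Here $z=z(\lambda)$ and $z'=T_iT_j^{-1}z$, and the functions with first index $i$ are evaluated at
\begin{equation}\label{y}
y_i=z_i,\qquad y_l=z_l/q\quad(l\ne i).
\end{equation}
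By \eqref{parameters}, one has the equalities of multisets
\begin{equation}\label{multisets}
\{g_1,g_2,g_1',g_2'\}=\{1/c,\ d_0/q,\ d_1/q,\ d_2/q\},\qquad\{\sigma,\sigma'\}=\{1/qa,\ b/q^2\}.
\end{equation}

\begin{lemma}\label{identity}
Under \eqref{multisets}, the following identities hold between rational functions of $z_1,\dots,z_N$, with $Z=z_1\cdots z_N$ in $E_0$:
\begin{gather}
C^2\,\delta_i(z)\delta_j(z')\,\frac{\chi_{ij}\chi_{ij}'}{y_iy_j}=A_{ij}(z)A_{ji}(z'),\label{off}\\
C\sum_{i=1}^N\frac{\delta_i(z)\,\xi_i\,\xi'_i}{z_i}+\sum_{i\ne j}A_{ij}(z)=E_0.\label{diag}
\end{gather}
\end{lemma}
\begin{proof}
Fix $i\ne j$. In the variables \eqref{y} define
\begin{gather*}
\alpha_i^+=\frac{(1-cy_i)\prod_{l\ne i,j}(1-qay_iy_l)}{\prod_{l\ne i}(1-y_i/qy_l)},\qquad
\alpha_i^-=\frac{\prod_s(1-d_s/qy_i)\prod_{l\ne i,j}(1-b/q^2y_iy_l)}{\prod_{l\ne i}(1-y_l/y_i)},\\
h_i=\frac{q^{N-1}G(y_i)G'(y_i)}{(\sigma\sigma')^{n-1}\,y_i}\;\frac{\prod_{l\ne i,j}(\sigma-y_iy_l)(\sigma'-y_iy_l)}{\prod_{l\ne i}(y_l-y_i)(qy_l-y_i)},
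\end{gather*}
where $G'(x)=(x-g_1')(x-g_2')$. Define $\alpha_j^\pm$ and $h_j$ by exchanging $i$ and $j$. Then $A_{ij}(z)=\alpha_i^+\alpha_j^-$ and $A_{ji}(z')=\alpha_j^+\alpha_i^-$, while \eqref{multisets} gives $\alpha_i^+\alpha_i^-=Ch_i\,y_j/y_i$. Both sides of \eqref{off} are therefore equal to $C^2h_ih_j$.

Let $\Phi$ be the left-hand side of \eqref{diag}. It is symmetric, so its simple poles at $z_i=z_j$ cancel. At $z_j=qz_i$, that is at $y_j=y_i$, only two terms are singular. The term $\delta_i\xi_i\xi_i'/z_i$ has a simple pole with the same residue as $h_i$. Since $\alpha_j^-/\alpha_i^-\to-1$, the term $A_{ij}$ has the same residue as $-Ch_i$. Hence $\Phi$ is a symmetric Laurent polynomial.

Now take $z_i=u_i\tau^{\omega_i}$ with $\omega_1>\dots>\omega_N$ and $\omega_{N+1-i}=-\omega_i$, and let $\tau\to\infty$. Write $x^\pm=\max(\pm x,0)$. Using $\sum_l(x+\omega_l)^\pm=\sum_l(x-\omega_l)^\pm$, one finds
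\[
\delta_i=O(1),\qquad\pi_i=O(\tau^{-2\omega_i^+}),\qquad A_{ij}=O(\tau^{\,\omega_j^--\omega_i^+-|\omega_i+\omega_j|}).
\]
Thus $\xi_i=O(1)$ for $i\le n$ and $\xi_i=O(z_i)$ for $i>n$, and the first sum in \eqref{diag} tends to $0$. The exponent for $A_{ij}$ is never positive. It vanishes only if $i+j=N+1$, or if $i\le n$ and $i+j>N+1$. So $\Phi$ stays bounded. Being symmetric, it can then only contain powers of $Z$.

To find its value, choose $u_lu_{N+1-l}=b$ for $l<n$, leaving $Z$ arbitrary. This kills the terms with $i\le n$ and $i+j>N+1$. For $i\le n$,
\[
A_{N+1-i,\,i}\to t^{i-1},\qquad A_{i,\,N+1-i}\to\frac{cd_0d_1d_2\,t^{N-1-i}}{q\,u_iu_{N+1-i}}.
\]
By \eqref{E-explicit}, these limits add up to $E_0$.
\end{proof}

\subsection{The Racah coefficients}
Call two partitions \emph{neighbours} if $z[\kappa']=T_iT_j^{-1}z[\kappa]$ for some $i\neq j$, and put $A(\kappa,\kappa')=A_{ij}(z[\kappa])$ in that case. Every $\kappa\ne0$ has a neighbour $\kappa^-$ of smaller degree. It is obtained by removing a box from the last row if the length of $\kappa$ is odd, and from each of the last two rows if the length is even. The set $\cP$ is stable under $\kappa\mapsto\kappa^-$, and is therefore connected. The operator $D$ acts on functions on $\cP$ by
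\[
(D\rho)(\kappa)=\sum_{\kappa'\in\cP}A(\kappa,\kappa')\big(\rho(\kappa')-\rho(\kappa)\big).
\]

Each linear factor of $A_{ij}$ cancels a factor of one of the infinite products in \eqref{weight}. Inspection of what remains shows that
\begin{equation}\label{balance}
\Delta(z)A_{ij}(z)=\Delta(z')A_{ji}(z'),\qquad z'=T_iT_j^{-1}z.
\end{equation}
Write $z[0]=x$ and $z_i[\kappa]=q^{\beta_i}x_i$, and let $(x;q)_j=(x;q)_\infty/(xq^j;q)_\infty$ for all $j\in\mathbb Z$. The quotient $\Delta(z[\kappa])/\Delta(z[0])$, formed factor by factor, is
\begin{equation}\label{w}
w(\kappa)=\prod_{i<j}\frac{(ax_ix_j;q)_{\beta_i+\beta_j}\,(b/x_ix_j;q)_{-\beta_i-\beta_j}}{(x_i/x_j;q)_{\beta_i-\beta_j}\,(x_j/x_i;q)_{\beta_j-\beta_i}}\prod_{i=1}^N(cx_i;q)_{\beta_i}\prod_{s=0}^2(d_s/x_i;q)_{-\beta_i}.
\end{equation}
The symbols $(1;q)_j$ that occur here have $j\le0$, so $w(\kappa)$ is a non-zero rational function of the parameters. By \eqref{balance},
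\begin{equation}\label{reversible}
w(0)=1,\qquad w(\kappa)A(\kappa,\kappa')=w(\kappa')A(\kappa',\kappa).
\end{equation}

\begin{theorem}\label{Racah}
At a Racah point, $w$ and $\hat w$ are positive on $\cP$. For each $\nu\in\cP$ there is a unique function $\rho_\nu$ on $\cP$ with $D\rho_\nu=E(\nu)\rho_\nu$ and $\rho_\nu(0)=1$. One has $\rho_\nu(\kappa)=\hat\rho_\kappa(\nu)$, and for a suitable choice of phases
\begin{equation}\label{U}
\langle\hat f_\nu,f_\kappa\rangle=\sqrt{\frac{w(\kappa)\,\hat w(\nu)}{\Omega}}\;\rho_\nu(\kappa),\qquad\Omega=\sum_{\kappa\in\cP}w(\kappa).
\end{equation}
\end{theorem}
\begin{proof}
\emph{Signs.} Let $z=z(\lambda)$ with $\lambda\in\Lambda$. By \eqref{lower}--\eqref{pairs}, a factor of the numerator of $A_{ij}(z)$ vanishes exactly when $\lambda+\ve_i-\ve_j\notin\Lambda$. If none vanishes, the negative factors of the numerator are the following: $1-d_0/z_j$ and $1-d_1/z_j$; $1-d_2/z_j$ if $j\le n$; $1-cz_i$ if $i>n$; $1-az_iz_l$ if $i+l\ge N+2$; and $1-b/z_jz_l$ if $j+l\le N+1$. There are $N+i-j+1$ of them. The denominator is then non-zero and has $N+i-j-1$ negative factors. Thus $A(\kappa,\kappa')>0$ for neighbours in $\cP$, and $w$ is finite and positive on $\cP$ by \eqref{reversible}.

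\emph{Diagonal entries.} Let $z$ tend to $z(\lambda)$ along a generic line in \eqref{diag}. The only indeterminate terms are $A_{i,i-1}$ and $\delta_i\xi_i\xi_i'/z_i$ when $\lambda_{i-1}=\lambda_i$. In that case, either $i=n+1$ and $\lambda_n=\lambda_{n+1}=m=m'$, or $i\ne n+1$ and $\lambda_{i-1}+\lambda_l=\lambda_i+\lambda_l=L=L'$ for $l=N+2-i$. In both cases two factors of the numerator of $A_{i,i-1}$ vanish, against one in the denominator. Moreover $\delta_i\to0$, while $\xi_i$ and $\xi_i'$ stay bounded. In the first case this is because $G(z_i)=G'(z_i)=0$. In the second it is because the numerators of $\pi_i,\pi_i'$ vanish and $z_i^2\ne\sigma=\sigma'$. The indeterminate terms therefore tend to $0$, and \eqref{B} gives
\[
B_{\kappa\kappa}=E_0-\sum_{\kappa'\in\cP}A(\kappa,\kappa').
\]

\emph{Phases.} Let $\tilde B$ be obtained from $B$ by replacing the off-diagonal entries by their absolute values. By \eqref{off} and \eqref{reversible},
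\[
\tilde B=w^{1/2}(D+E_0)\,w^{-1/2}.
\]
This matrix is irreducible and has the positive eigenvector $w^{1/2}$. By the Perron--Frobenius theorem, $E_0$ is its largest eigenvalue and is simple. But $E_0$ is also the eigenvalue of $B$ on $\hat f_0$. Put $U(\kappa,\nu)=\langle\hat f_\nu,f_\kappa\rangle$, and choose the phases of the $f_\kappa$ so that $\psi=U(\cdot,0)$ is non-negative. Then
\[
E_0=\langle B\psi,\psi\rangle\le\langle\tilde B\psi,\psi\rangle\le E_0.
\]
Equality on the right forces $\psi=(w/\Omega)^{1/2}$, and equality on the left then forces $B=\tilde B$.

It follows that $D$ has the simple eigenvalues $E(\nu)$, with eigenfunctions $U(\cdot,\nu)/U(\cdot,0)$. The same argument applies to the dual problem, whose Racah matrix is the transpose of $U$. For suitable phases of the $\hat f_\nu$ it gives $U(0,\nu)=\hat w(\nu)^{1/2}U(0,0)$. Hence
\[
\rho_\nu(\kappa)=\frac{U(\kappa,\nu)\,U(0,0)}{U(\kappa,0)\,U(0,\nu)}=\hat\rho_\kappa(\nu).\qedhere
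\]
\end{proof}

\section{Askey--Wilson polynomials for Gustafson's weight on $SU(N)$}
We now leave the representations aside. In this section the polynomials are constructed for generic parameters and for all $N\ge3$, and their main properties are proved.

\subsection{The polynomials}
Let $n=\lfloor N/2\rfloor$. For even $N$ we keep the definitions of Section 3. For odd $N$, the grid is \eqref{grid} with $\zeta=bc\,t^{n-1}$, and the first line of \eqref{dual} is replaced by
\begin{equation}\label{dual-odd}
(\hat a,\hat b,\hat c,\hat d_0,\hat d_1,\hat d_2)=(b/\eta,\ a\eta,\ c,\ d_0,\ d_1,\ d_2).
\end{equation}
In both cases $E(\nu)$ and $w(\kappa)$ are given by \eqref{E} and \eqref{w}, and \eqref{balance} and \eqref{reversible} hold.

Let $\mathbb K=\mathbb Q(q,a,b,c,d_0,d_1,d_2,Z)$, and let $\cA=\mathbb K[e_1,\dots,e_{N-1}]$ be the algebra of symmetric Laurent polynomials on the torus $z_1\cdots z_N=Z$. The operator $D$ acts on $\cA$. Indeed, the poles of $Df$ at $z_i=z_j$ cancel by symmetry, and $(T_iT_j^{-1}-1)f$ vanishes at $z_j=qz_i$.

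Give $e_j$ the degree $\min(j,N-j)$, and let $\cF_\ell\subset\cA$ consist of the elements of degree at most $\ell$. A column of height $j$ contributes $\lceil j/2\rceil$ to the degree of a partition. The numbers $\lceil j/2\rceil$ with $1\le j<N$ are a permutation of the numbers $\min(j,N-j)$, so that
\begin{equation}\label{dimension}
\dim\cF_\ell=\#\{\nu:\ \deg\nu\le\ell\}.
\end{equation}

\begin{theorem}\label{main}
Let $N\ge3$, and let $\nu,\kappa$ run over the partitions with at most $N-1$ parts.
\begin{enumerate}
\item[(i)] There is a unique $P_\nu\in\cA$ such that
\[
DP_\nu=E(\nu)P_\nu,\qquad P_\nu(z[0])=1.
\]
The $P_\nu$ with $\deg\nu\le\ell$ form a basis of $\cF_\ell$.
\item[(ii)] The duality $P_\nu(z[\kappa])=\hat P_\kappa(\hat z[\nu])$ holds.
\item[(iii)] With the sum taken over the neighbours of $\nu$, one has the recurrence relation
\[
\zeta\sum_{i=1}^N\Big(\frac1{z_i}-\frac1{z_i[0]}\Big)P_\nu(z)=\sum_{\nu'}\hat A(\nu,\nu')\big(P_{\nu'}(z)-P_\nu(z)\big).
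\]
\item[(iv)] There are commuting, algebraically independent $q$-difference operators $H_1,\dots,H_{N-1}$, with rational coefficients and shifts in $\Gamma$, such that $H_jP_\nu=e_j(\hat z[\nu])P_\nu$.
\item[(v)] Let $q,a,b,c,d_0,d_1,d_2$ be non-zero and of modulus less than $1$, let $|Z|=1$, and put $(f,g)=\int fg\,\Delta$, the integral being taken with the invariant measure on $\{|z_i|=1,\ z_1\cdots z_N=Z\}$. Away from the poles of the rational functions involved,
\[
(P_\nu,P_\kappa)=\delta_{\nu\kappa}\,\frac{(1,1)}{\hat w(\nu)}.
\]
\end{enumerate}
\end{theorem}

The constant $(1,1)$ is Gustafson's integral, whose value will not be needed. Together with (i) and (ii) we shall prove the auxiliary statement
\begin{equation}\label{star}
e_jP_\nu\in\operatorname{span}\{P_{\nu'}:\ \hat z[\nu']=q^\beta\hat z[\nu]\text{ for some }\beta\in\Gamma\}.
\end{equation}
As before, the indeterminate $q$ may be identified with a transcendental number in $(0,1)$.

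\subsection{Existence and duality for even $N$}
Fix $\ell$, and choose $\ell'\ge\ell$ with $D\cF_\ell\subset\cF_{\ell'}$. At a Racah point, define a map $J$ from symmetric Laurent polynomials to $\cH$ by
\[
Jf=\sum_{\kappa\in\cP}f(z[\kappa])\,U(\kappa,0)\,f_\kappa.
\]
If $K,M,M'$ are large, then $\cP$ contains all partitions of degree at most $\ell$, as well as a large cube of lattice points. The map $J$ is then injective on $\cF_{\ell'}$.

By the proof of Theorem \ref{Racah}, $J1=\hat f_0$ and $JD=(B-E_0)J$. Moreover $J(e_jf)$ is a multiple of $Q_{N-j}Jf$. By \eqref{support} for the dual problem, $Q_{N-j}\hat f_\nu$ only involves the $\hat f_{\nu'}$ allowed in \eqref{star}, with $\deg\nu'\le\deg\nu+\min(j,N-j)$. Hence $J\cF_\ell$ lies in the span of the $\hat f_\nu$ with $\deg\nu\le\ell$, and by \eqref{dimension} it equals this span. At such a Racah point, $D$ therefore preserves $\cF_\ell$ and has there the simple eigenvalues $E(\nu)$, $\deg\nu\le\ell$. The eigenvectors can be normalized to take the values $\rho_\nu(\kappa)$ at $z[\kappa]$.

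These points are Zariski dense. Thus $D$ preserves $\cF_\ell$ over $\mathbb K$, with the same characteristic polynomial. The spectral projector
\[
\Pi_\nu=\prod_{\deg\nu'\le\ell,\ \nu'\ne\nu}\frac{D-E(\nu')}{E(\nu)-E(\nu')}
\]
on $\cF_\ell$ is regular at each of these points. At any one of them, $(\Pi_\nu f)(z[0])\ne0$ for some monomial $f\in\cF_\ell$ in the $e_j$. Hence
\[
P_\nu=\Pi_\nu f\big/(\Pi_\nu f)(z[0])
\]
exists, is regular at that point, and takes there the values $\rho_\nu(\kappa)$. This proves (i). Statement (ii) holds on a dense set by Theorem \ref{Racah}, and hence identically. So does \eqref{star}, which asserts the vanishing of certain $\Pi_{\nu'}(e_jP_\nu)$.

\subsection{The recurrence relation}
For either parity of $N$, statement (iii) follows from (i) and (ii). The grid \eqref{grid} satisfies, for indices less than $N$,
\[
z_{2i-1}z_{2i}=b\,q^{\kappa_{2i-1}-\kappa_{2i}},\qquad az_{2i}z_{2i+1}=q^{\kappa_{2i+1}-\kappa_{2i}}.
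\]
In addition, $z_{N-1}=d_0q^{\kappa_{N-1}}$ if $N$ is even and $cz_{N-1}=q^{-\kappa_{N-1}}$ if $N$ is odd. Hence $A_{ij}(z[\kappa])=0$ whenever the shift does not lead to a partition. Evaluating $\hat D\hat P_\kappa=\hat E(\kappa)\hat P_\kappa$ at $\hat z[\nu]$ and using (ii), we obtain (iii) at all the points $z[\kappa]$. These are Zariski dense in the torus.

The recurrence relation tells us when the parameters may be specialized.

\begin{lemma}\label{special}
Let $N$ be even, and let $\cV$ be an irreducible subvariety of the parameter space on which the functions $E(\nu)$ are pairwise distinct. If the coefficients $\hat A(\nu^-,\nu)$, $\hat A(\nu^{--},\nu^-),\dots$ along the path from $\nu$ to $0$ are regular and non-zero at the generic point of $\cV$, then $P_\nu$ is regular there.
\end{lemma}
\begin{proof}
By (iii), $\hat A(\nu^-,\nu)P_\nu=\zeta\,\Pi_\nu\big(e_1(1/z)P_{\nu^-}\big)$. The projector is regular at the generic point of $\cV$, and the result follows by induction.
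\end{proof}

The hypothesis on the eigenvalues is read off from \eqref{E-explicit}. It holds whenever $t$ and $cd_0d_1d_2/b$ are independent on $\cV$ and $b^n/Z$ is either constant or independent of them. This covers all the cases used below.

\subsection{Existence and duality for odd $N$}
Let $N=2n+1$. For $h\ge0$, consider the polynomials in $N'=N+2h+1$ variables on the hypersurface $\cV_h$ defined by $cd_0t^h=1$, which is stable under \eqref{dual}. Freeze $2h+1$ of the variables at the values that they have in $z[0]$:
\begin{equation}\label{frozen}
(z_N,\dots,z_{N'-1})=(d_0t^h,\ b/d_0t^h,\ d_0t^{h-1},\ \dots,\ b/d_0t,\ d_0).
\end{equation}
The first of these is $1/c$, the last is $d_0$, and consecutive ones have products alternately equal to $b$ and $1/a$. If $z_i$ is frozen, $A_{ij}$ thus vanishes unless $z_j$ is frozen and $az_iz_j=1$. If $z_j$ is frozen, it vanishes unless $z_i$ is frozen and $z_iz_j=b$. So $A_{ij}=0$ as soon as one of its two variables is frozen. In the other coefficients, the product over the frozen variables telescopes to
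\[
\frac{1-az_i/c}{1-cz_i}\cdot\frac{1-b/d_0z_j}{1-d_0/z_j}.
\]
Restriction to \eqref{frozen} therefore intertwines $D$ with the operator \eqref{D} in the remaining $N$ variables, taken at the parameters
\begin{equation}\label{phi}
(a,\ b,\ a/c,\ b/d_0,\ d_1,\ d_2,\ Z/b^hd_0).
\end{equation}
It maps $\cF_\ell$ into $\cF_\ell$, since $e_j$ becomes a combination of the $e_i$ with $i\le j$ and $N-i\le N'-j$. If $\kappa$ has at most $N-1$ parts, then $z[\kappa]$ satisfies \eqref{frozen}, and its other coordinates form the grid point in $N$ variables. Finally, the substitution \eqref{phi} carries the duality \eqref{dual} into the duality \eqref{dual-odd}, up to the rescaling \eqref{scaling} with $\theta=d_1d_2/q$. In particular, the two meanings of $E(\nu)$ agree.

Let $\nu$ have at most $N-1$ parts. The hypersurface $\cV_h$ is parametrized by the dual parameters other than $\hat c$. The coefficient $\hat A(\nu^-,\nu)$ is non-zero for generic parameters, and it contains $\hat c$ only through a factor $1-\hat c\hat z_i$ with $i<N$ odd. On $\cV_h$, the product $\hat c\hat z_i$ is a power of $q$ times a positive power of $t$. Lemma \ref{special} thus applies, and $P_\nu$ restricts to an eigenfunction in $\cF_{\deg\nu}$ with value $1$ at $z[0]$.

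By \eqref{dimension}, these restrictions give bases of the spaces $\cF_\ell$ in $N$ variables, and they inherit (ii). They also inherit \eqref{star}. Indeed, each $e_j$ in $N$ variables is the restriction of a linear combination of the $e_i$ in $N'$ variables. A component $\Pi_{\nu'}(e_iP_\nu)$ for which $\nu'$ has $N$ or more parts restricts to zero, because $E(\nu')$ is not in the spectrum.

The image of $\cV_h$ under \eqref{phi} is the hypersurface $cd_0=t^{h+1}$, and the union of these hypersurfaces is Zariski dense. The last paragraph of Subsection 4.2, with their generic points in place of the Racah points, now gives (i), (ii) and \eqref{star} for odd $N$. Statement (iii) follows.

\subsection{Commuting operators and orthogonality}
Define $H_j$ on $\cA$ by the eigenvalue equations in (iv). Write \eqref{star} for $e_j\hat P_\kappa$, evaluate it at $\hat z[\nu]$ and use (ii). This expresses $(H_jf)(z[\kappa])$ as a combination of the values $f(q^\beta z[\kappa])$, $\beta\in\Gamma$, with coefficients independent of $f\in\cA$. Hence, for any $f_0,\dots,f_{|\Gamma|}\in\cA$, the determinant with rows
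\[
\big((H_jf_i)(z),\ (f_i(q^\beta z))_{\beta\in\Gamma}\big)
\]
vanishes on the grid, and thus identically. The maps $f\mapsto f(q^\beta z)$ are distinct ring homomorphisms, so they are linearly independent over the rational functions. We may therefore fix $f_1,\dots,f_{|\Gamma|}$ with $\det f_i(q^\beta z)\ne0$. Expansion along the row of $f_0$ exhibits $H_j$ as a difference operator. The $H_j$ commute on $\cA$, and by the same linear independence they commute as difference operators. They are algebraically independent because the points $\hat z[\nu]$ are Zariski dense. This proves (iv).

For (v), we may assume by continuity that $q$ and the parameters are algebraically independent. In $\Delta A_{ij}$, the denominators $(cz_i;q)_\infty$, $(az_iz_l;q)_\infty$, $(d_s/z_j;q)_\infty$ and $(b/z_jz_l;q)_\infty$, with $l\ne i,j$, have lost their first factors. This function is therefore holomorphic for $1\le|z_i|=|z_j|^{-1}\le|q|^{-1}$, the other variables being on the unit circle. Shifting the contour and using \eqref{balance}, we get
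\[
\int\Delta A_{ij}\,(T_iT_j^{-1}f)\,g=\int\Delta A_{ji}\,f\,(T_jT_i^{-1}g).
\]
Thus $D$ is symmetric and the $P_\nu$ are orthogonal. Multiplication by $e_1(1/z)$ is symmetric too, so (iii) gives
\[
\hat A(\nu,\nu')\,(P_{\nu'},P_{\nu'})=\hat A(\nu',\nu)\,(P_\nu,P_\nu)
\]
for neighbours $\nu,\nu'$. By \eqref{reversible}, the product $\hat w(\nu)(P_\nu,P_\nu)$ does not depend on $\nu$. This completes the proof of Theorem \ref{main}.\qed

\section{Special values of the parameters}
Three specializations are examined in this section. They lead to the Racah coefficients, to the Koornwinder polynomials and to the $q$-Bannai--Ito polynomials.

\subsection{The Racah coefficients as orthogonal polynomials}
In Subsection 4.2 the representations were large compared with $\nu$. This restriction is now removed.

\begin{theorem}\label{truncation}
Let $N=2n\ge4$, impose the truncation conditions \eqref{trunc} with arbitrary $K,M,M'\ge0$, and let $\kappa,\nu,\nu'\in\cP$. Then $P_\nu(z[\kappa])$ is a rational function on $\cT$, regular at every Racah point, and
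\[
\sum_{\kappa\in\cP}w(\kappa)\,P_\nu(z[\kappa])\,P_{\nu'}(z[\kappa])=\delta_{\nu\nu'}\,\frac{\Omega}{\hat w(\nu)}.
\]
For all modules $W,R,W',R'$ as in Section 3, the Racah coefficients of $U_q(\gl_{2n})$ are
\[
\langle\hat f_\nu,f_\kappa\rangle=\sqrt{\frac{w(\kappa)\,\hat w(\nu)}\Omega}\;P_\nu(z[\kappa]),
\]
with the parameters \eqref{parameters}.
\end{theorem}
\begin{proof}
The coefficients $\hat A(\nu^-,\nu)$ are regular and positive at the Racah points. By Lemma \ref{special}, $P_\nu$ is regular at the generic point of $\cT$. On $\cT$, the conditions \eqref{trunc} make $A(\kappa,\kappa')$ vanish when $\kappa\in\cP$ and $\kappa'\notin\cP$. The values $P_\nu(z[\kappa])$ therefore solve the finite linear system $D\rho=E(\nu)\rho$, $\rho(0)=1$. At a Racah point this system has regular coefficients and the unique solution $\rho_\nu$. By Cramer's rule, $P_\nu(z[\kappa])$ is regular there and equals $\rho_\nu(\kappa)$. The second formula is now \eqref{U}. The first expresses the unitarity of the Racah matrix, and it extends to $\cT$ by density.
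\end{proof}

\subsection{The Koornwinder polynomials}
Let $N=2n\ge4$ and $Z=b^n$. By \eqref{scaling} we may take $b=Z=1$, so that $a=t$.

\begin{theorem}\label{reduction}
For a partition $\mu$ with at most $n$ parts, let $\nu=(\mu_1,\mu_1,\dots,\mu_{n-1},\mu_{n-1},\mu_n)$. At $b=Z=1$,
\[
P_\nu(x_1,x_1^{-1},\dots,x_n,x_n^{-1})=\frac{K_\mu(x_1,\dots,x_n)}{K_\mu(d_0t^{n-1},\dots,d_0t,d_0)},
\]
where $K_\mu$ has the parameters $t$ and $(t_0,t_1,t_2,t_3)=(d_0,d_1,d_2,c)$.
\end{theorem}
\begin{proof}
The hypersurface $Z=b^n$ contains the varieties $\cT$ with $K=0$, and $\nu\in\cP$ if $M,M'\ge\mu_1$. By the preceding proof, $P_\nu$ has no pole along this hypersurface. At the point $(x_1,x_1^{-1},\dots,x_n,x_n^{-1})$, the factors $1-b/z_jz_l$ kill $A_{ij}$ unless $z_iz_j=1$. The surviving terms of \eqref{D} are those of \eqref{Koornwinder}. By \eqref{E-explicit}, $E(\nu)$ is the eigenvalue \eqref{K-eigen}, which is simple. The normalization follows from $P_\nu(z[0])=1$.
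\end{proof}

The case $K=0$ of Theorem \ref{truncation} is the one in which $W$ or $W'$ is itself a rectangle. The set $\cP$ then consists of the doubled partitions above with $\mu_1\le\min(M,M')$. The Racah coefficients for three rectangles and one near-rectangle are thus the multivariable $q$-Racah polynomials of \cite{vDS}, with $t=q^{1+|L-L'|}$. The parameter values obtained in this way are Zariski dense among all Koornwinder parameters. Four rectangles give $t=q$.

\subsection{One variable}
For $N=2$, the operator \eqref{D} is the Askey--Wilson operator in $z_1/\sqrt Z$, and its normalized eigenfunctions are
\[
P_\nu(z_1,z_2)={}_4\varphi_3\left(\genfrac{}{}{0pt}{}{q^{-\nu},\ cd_0d_1d_2q^{\nu-1}/Z,\ d_0/z_1,\ d_0/z_2}{cd_0,\ d_0d_1/Z,\ d_0d_2/Z};q,q\right).
\]
With $Z=-1$ and a negative base, these are the $q$-Bannai--Ito polynomials of \cite{GVZ} in the variable $z_1-z_1^{-1}$, with parameters $(d_0,-c,-d_1,-d_2)$. Theorem \ref{main} allows $Z=-1$ and $-1<q<0$, so it also extends those polynomials to any number of variables.

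\section{Conclusion}
A self-dual family of orthogonal polynomials has been attached to the weight \eqref{weight} for every $N$. It has one parameter more than the Koornwinder family, which it contains, and for even $N$ it gives the Racah coefficients of $U_q(\gl_N)$ for two rectangles and two near-rectangles.

Some questions remain. The polynomials are determined here by their difference equation or by their recurrence relation, and we have not obtained a binomial or combinatorial formula for them. The weight \eqref{weight} is in general complex on the torus, and the only positive measures exhibited are the discrete ones of Theorem \ref{truncation}. For odd $N$ the polynomials were obtained by restriction, and a direct interpretation through $U_q(\gl_N)$ has not been given. Finally, since Gustafson's integral has an elliptic extension \cite{Sp}, it is natural to look for elliptic biorthogonal functions that degenerate to the $P_\nu$.

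\end{document}
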